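\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}
\newtheorem{rk}[thm]{Remark}
\newtheorem{warn}[thm]{Warning}
\numberwithin{equation}{section}

\newcommand{\bS}{\mathbb S}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Perm}{\mathrm{Perm}}
\newcommand{\Sym}{\mathrm{Sym}}
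\newcommand{\St}{\mathrm{St}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TR}{\mathrm{TR}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\Kinv}{K^{\mathrm{inv}}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\fib}{\mathrm{fib}}

\title[The homotopy limit problem for $A$-theory]{On the homotopy limit problem for the\\ algebraic $K$-theory of spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Thomason's \emph{homotopy limit problem} asks when algebraic $K$-theory commutes with homotopy fixed points. We study it for Waldhausen's $A$-theory. Let a finite $p$-group $G$ act on a finite complex $X$ with simply connected or empty fixed point sets. We prove that, after $p$-completion and in degrees at least $3$, the spectrum $A(X)^{hG}$ is the $K$-theory of those homotopy equivariant objects that are generated by finite $G$-complexes over $X$. For a point this is a Segal conjecture for the $K$-theory of the sphere spectrum, and for a free action it is a Galois descent theorem for $A$-theory. The analogue for topological cyclic homology holds in all degrees.

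We moreover compute the $K$-theory of \emph{all} homotopy actions of a cyclic $p$-group on $p$-complete finite spectra. The result shows that the above restriction on the objects is necessary.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
Equivariant algebraic $K$-theory assigns to a suitable category $\cC$ with an action of a finite group $G$ a genuine $G$-spectrum, whose fixed points are the $K$-theory $K(\cC^{hG})$ of the category of equivariant objects. For the trivial action these are the $G$-objects in $\cC$, and letting $G$ vary leads to Schwede's \emph{global algebraic $K$-theory} \cite{schwede}. One of the oldest questions about these constructions is how much they know that the single spectrum $K(\cC)$ does not.

\subsection*{The homotopy limit problem}
Thomason \cite{thomason} made this precise by asking when the natural map
\begin{equation*}\tag{$*$}
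K(\cC^{hG})\longrightarrow K(\cC)^{hG}
\end{equation*}
is an equivalence, at least after a completion and in high degrees. He observed that several central problems of topology and arithmetic have this form. For finite sets with trivial action one gets the Segal conjecture, proven by Carlsson \cite{carlsson}. For vector spaces with a Galois action one gets a form of the Quillen--Lichtenbaum conjecture, now a consequence of the work of Rost and Voevodsky \cite{ro,cm}. The Atiyah--Segal completion theorem is another instance, and there is also a hermitian version \cite{bkso}.

No general theorem can explain these examples. By work of Lenz \cite{lenz,g-global}, symmetric monoidal categories with $G$-action model all connective $G$-spectra, and likewise in the global setting. Thus, $(*)$ can fail as badly as the passage from fixed points to homotopy fixed points can fail for any connective $G$-spectrum, and a positive answer always reflects something special about $\cC$.

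\subsection*{The algebraic \texorpdfstring{$K$}{K}-theory of spaces}
We will be concerned with the category $\Perf(X)$ of compact local systems of spectra on a space $X$. Its $K$-theory is Waldhausen's $A(X)$, which controls the stable $h$-cobordism spaces of manifolds \cite{wjr}; for a point, $\Perf(*)=\Sp^\omega$ is the category of finite spectra and $A(*)=K(\bS)$. Equivariant versions of $A$-theory were constructed by Malkiewich and Merling \cite{mm}, who also identified $(*)$ with the coassembly map of bivariant $A$-theory \cite{mm-coassembly}.

Little seems to be known about $(*)$ in this case. Malkiewich \cite{malkiewich} showed that for trivial actions its composite with the assembly map is the norm, which yields splittings after $K(n)$-localization. Clausen, Mathew, Naumann, and Noel \cite[Theorem~C]{cmnn} proved that $T(n+1)$-local $K$-theory commutes with homotopy fixed points for $p$-groups acting on categories of chromatic height at most $n$. However, $\Perf(X)$ has unbounded height, and we are interested in $A(X)$ itself rather than in its chromatic localizations.

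\subsection*{New results}
Let $X$ be a $G$-space. Every finite $G$-complex over $X$ defines an object of $\Perf(X)^{hG}$, and we write $\Perm_G(X)$ for the thick subcategory generated by these. We call $X$ \emph{admissible} if it is a non-empty finite $G$-CW-complex and each $X^H$ is either empty or simply connected. Our main result is:

\begin{introthm}[see Theorem~\ref{thm:K}]\label{intro:K}
Let $G$ be a finite $p$-group and let $X$ be an admissible $G$-complex. After $p$-completion, the map
\begin{equation*}
K(\Perm_G(X))\longrightarrow A(X)^{hG}
\end{equation*}
is an isomorphism on $\pi_i$ for $i\ge3$ and injective on $\pi_2$.
\end{introthm}

For arbitrary finite groups the same holds after completing also at the augmentation ideal of the Burnside ring (Corollary~\ref{cor:completion}). The two extreme cases of the theorem are counterparts of Thomason's two main examples.

If $X$ is a point, we obtain a \emph{Segal conjecture for $A(*)$}: in the above range, $A(*)^{BG}$ is $p$-adically built from $A(BG)$ and one copy of $K(\bS_p[W_GH])$ for each conjugacy class of non-trivial subgroups $H$, where $W_GH$ is the Weyl group and $\bS_p$ is the $p$-complete sphere.

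If the action is free, we obtain \emph{Galois descent}: for a connected finite complex $M$ whose fundamental group $G$ is a finite $p$-group, the transfer
\begin{equation*}
A(M)\longrightarrow A(\widetilde M)^{hG}
\end{equation*}
to the universal cover is a $p$-adic equivalence in degrees $\ge3$, and so is the corresponding map of smooth Whitehead spectra (Corollary~\ref{cor:galois}).

The restriction on the degrees comes from the Quillen--Lichtenbaum conjecture. For topological cyclic homology there is none:

\begin{introthm}[see Theorem~\ref{thm:TC}]\label{intro:TC}
Let $G$ be a finite $p$-group and let $X$ be an admissible $G$-complex. Then the natural map
\begin{equation*}
\bigoplus_{(H)}\TC\big(X^H_{hW_GH}\big)\longrightarrow\TC(X)^{hG}
\end{equation*}
is a $p$-adic equivalence.
\end{introthm}

It remains to ask what happens if we use all of $\Perf(X)^{hG}$. Already for a point this amounts to determining the \emph{Swan $K$-theory} of the sphere, and very few such computations are known even on $\pi_0$, cf.~\cite[Section~1]{cmnn}. We answer this for cyclic groups:

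\begin{introthm}[see Theorem~\ref{thm:swan}]\label{intro:swan}
The category $\Fun(BC_{p^n},\Perf(\bS_p))$ is generated as a thick subcategory by smash products of orbits with spheres of $p$-adic virtual representations, and
\begin{equation*}
K\big(\Fun(BC_{p^n},\Perf(\bS_p))\big)\simeq\bigoplus_{i=0}^n\ \bigoplus_{(\Z_p/\Z)^i}K(\bS_p[C_{p^{n-i}}]).
\end{equation*}
\end{introthm}

Together with Theorem~\ref{intro:K} this settles the literal form of Thomason's problem for cyclic $p$-groups acting trivially on finite spectra: $p$-adically and in degrees $\ge3$ the map $(*)$ is split surjective, and its kernel consists of the summands with non-zero index (Corollary~\ref{cor:kernel}). For non-cyclic $p$-groups we still obtain split surjectivity, but we do not determine the kernel.

\subsection*{Strategy}
The analogue of Theorem~\ref{intro:TC} is false for $\THH$, and even for each of the fixed point spectra $\TR^k=\THH^{C_{p^k}}$. We show that on $\TR^k$ both sides are assembled from the same pieces, indexed by coverings $T\to S^1$ with a fibrewise $G$-action. The source sees those $T$ for which $T/G$ has degree at most $p^k$, and the target sees those whose components have degree at most $p^k$. These degrees differ by a factor of at most $|G|$, so the difference disappears in the limit over $k$.

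Several ingredients are adaptations of known ideas. The use of traces of endomorphisms to describe $\TR$ goes back at least to Betley and Schlichtkrull \cite{bs}, and Lemma~\ref{lemma:vanishing} is an equivariant form of a special case of Schlichtkrull's description of transfers \cite{schlichtkrull}. For the trivial group, the statement about free loop spaces in Proposition~\ref{prop:loops} is known, see \cite{bblr} and \cite[Section~IV.3]{ns}. The algebra behind Theorem~\ref{intro:swan} is a variation of the $\Ext$-calculations of \cite{ldma,agm}.

\subsection*{Outline}
In Section~\ref{sec:reminder} we recall trace methods and the Segal conjecture, and we define the comparison maps. Section~\ref{sec:loops} extends the Segal conjecture to the loop spaces we need. In Section~\ref{sec:TC} we compute traces of permutations and prove Theorem~\ref{intro:TC}, from which Theorem~\ref{intro:K} is deduced in Section~\ref{sec:K}. Finally, Section~\ref{sec:swan} is devoted to Theorem~\ref{intro:swan}.

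\section{A reminder on traces and the Segal conjecture}\label{sec:reminder}
We work with $\infty$-categories and fix a prime $p$. We write $K$ for non-connective $K$-theory and $\bS[B]=\Sigma^\infty_+B$. A \emph{$p$-adic equivalence} is a map that becomes an equivalence modulo $p$. A spectrum is \emph{$n$-truncated} if its homotopy groups vanish above degree $n$, and a map is $n$-truncated if its fibre is; both notions are stable under limits. Simply connected spaces are non-empty and connected.

\subsection{Traces}
For a space $B$, the category $\Perf(B)=\Fun(B,\Sp)^\omega$ is the free idempotent complete stable category on $B$: there is a map $y\colon B\to\Perf(B)^\simeq$, and exact functors $\Perf(B)\to\cC$ correspond to maps $B\to\cC^\simeq$. We write $A(B)$, $\THH(B)$, $\TC(B)$, etc.\ for the respective invariants of $\Perf(B)$.

For a small stable category $\cC$ we view $\THH(\cC)$ as a genuine cyclotomic spectrum \cite{bm} and set $\TR^k(\cC)=\THH(\cC)^{C_{p^k}}$. There are natural maps
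\begin{equation*}
R\colon\TR^{k+1}(\cC)\to\TR^k(\cC),\qquad\gamma_k\colon\TR^k(\cC)\to\THH(\cC)^{hC_{p^k}},
\end{equation*}
and $\TC$ is $p$-adically the fibre of a natural self-map of $\TR=\lim_R\TR^k$. By \cite{bhm}, see also \cite[Section~IV.3]{ns}, $\THH(B)$ is the genuine suspension spectrum of the free loop space $LB$, naturally in $B$ and compatibly with products. Precomposition with the standard covering $c_k\colon S^1\to S^1$ of degree $p^k$ gives maps
\begin{equation}\label{eq:loops-to-TR}
LB\xrightarrow{c_k^*}(LB)^{C_{p^k}}\longrightarrow\Omega^\infty\TR^k(B),
\end{equation}
and these are compatible with $R$.

\begin{constr}\label{constr:trace}
Let $\cC$ be idempotent complete. Taking $B=\cC^\simeq$ and composing with the counit $\Perf(\cC^\simeq)\to\cC$, we obtain from $LB\to\Omega^\infty\bS[LB]$ and from \eqref{eq:loops-to-TR} natural maps
\begin{equation*}
\tr\colon L(\cC^\simeq)\to\Omega^\infty\THH(\cC),\qquad\tau_k\colon L(\cC^\simeq)\to\Omega^\infty\TR^k(\cC).
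\end{equation*}
The first one is $S^1$-equivariant, and we have
\begin{equation}\label{eq:tau}
R\tau_{k+1}\simeq\tau_k,\qquad\gamma_k\tau_k\simeq\tr^{hC_{p^k}}\circ c_k^*.
\end{equation}
Source and target of $\tr$ preserve finite products in $\cC$, and the category of stable categories is semiadditive. Thus, $\tr$ is naturally a map of commutative monoids in spaces with $S^1$-action, where the source carries the direct sum.
\end{constr}

We write $\Kinv$ for the $p$-completed fibre of the cyclotomic trace $K\to\TC$. This is a localizing invariant, and we will use two facts about it.

\begin{thm}\label{thm:kinv}
\begin{enumerate}
\item For every connective ring spectrum $R$, the map $\Kinv(R)\to\Kinv(\pi_0R)$ is an equivalence.
\item If $R$ is a $\Z_p$-algebra that is finitely generated as a module, then the trace identifies the $p$-completed connective $K$-theory of $R$ with the connective cover of $\TC(R)^\wedge_p$. In particular, $\Kinv(R)$ is $0$-truncated.
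\end{enumerate}
\end{thm}
\begin{proof}
The first statement is the theorem of Dundas--Goodwillie--McCarthy \cite{dgm}, and the second one is due to Hesselholt and Madsen \cite{hm}.
\end{proof}

\subsection{Orbits and the comparison maps}
We write $\Sym(B)=\coprod_n(B^n)_{h\Sigma_n}$ for the free commutative monoid on $B$, i.e.~the space of finite sets with a map to $B$. There are evident monoid maps from $\Sym(B)$ to $\Omega^\infty\bS[B]$ and to $\Perf(B)^\simeq$.

\begin{constr}\label{constr:theta}
Let $G$ be a finite group and let $X$ be a genuine $G$-space. We write
\begin{equation*}
O_G(X)\simeq\coprod_{(H)}X^H_{hW_GH}
\end{equation*}
for the space of transitive $G$-sets $S$ together with a $G$-map $S\to X$. Passing to the underlying finite set over $X$ defines a map $O_G(X)\to\Sym(X)^{hG}$. Composing with the two monoid maps above and extending, we get a map of spectra and an exact functor
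\begin{equation*}
\sigma_X\colon\bS[O_G(X)]\to\bS[X]^{hG},\qquad\Theta\colon\Perf(O_G(X))\to\Perf(X)^{hG}.
\end{equation*}
Thus, $\Theta$ sends $(x_s)_{s\in S}$ to $\bigoplus_{s\in S}y(x_s)$ with the permutation action. We define $\Perm_G(X)\subset\Perf(X)^{hG}$ as the thick subcategory generated by the image of $\Theta$.

For any functor $E$ from stable categories to spectra we write
\begin{equation*}
\theta\colon E(O_G(X))\longrightarrow E(\Perm_G(X))\longrightarrow E(X)^{hG}
\end{equation*}
for the resulting composite.
\end{constr}

\begin{rk}
By the splitting theorem for equivariant $A$-theory due to Badzioch and Dorabia{\l}a, see \cite{mm}, the spectrum $A(O_G(X))$ agrees in positive degrees with the fixed points of the genuine $G$-spectrum $A_G(X)$ of Malkiewich and Merling. We will not use this.
\end{rk}

\subsection{The Segal conjecture}
Let $\Gamma$ be a finite $p$-group.

\begin{defi}
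A genuine $\Gamma$-spectrum $E$ is \emph{Segal} if $E^H\to E^{hH}$ is a $p$-adic equivalence for all $H\subset\Gamma$. A $\Gamma$-space is Segal if its genuine suspension spectrum is.
\end{defi}

Segal spectra are closed under limits, retracts, restriction, induction, and fixed points for normal subgroups. By Carlsson's theorem \cite{carlsson}, finite $\Gamma$-complexes are Segal.

The Segal--tom Dieck splitting \cite[Section~V.11]{lms} identifies $(\Sigma^\infty_+Y)^\Gamma$ with $\bS[O_\Gamma(Y)]$, in such a way that the map to the homotopy fixed points becomes $\sigma_Y$. In particular, $\sigma_Y$ is a $p$-adic equivalence whenever $Y$ is Segal. The following consequence of the splitting was already exploited in \cite{lmm}.

\begin{lemma}\label{lemma:retracts}
Let $Y$ be a Segal $\Gamma$-space and let $N\subset\Gamma$ be normal. Write $\cF$ for the family of subgroups meeting $N$ trivially. Then the $\Gamma/N$-spaces $Y^N$ and $E\cF\times_NY$ are Segal.
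\end{lemma}
\begin{proof}
By \cite[Theorem~V.11.1]{lms}, their suspension spectra are retracts of the $\Gamma/N$-spectrum $(\Sigma^\infty_+Y)^N$.
\end{proof}

For a spectrum $E$ with $\Gamma$-action we write $E^{\tau\Gamma}=\Phi^\Gamma F(E\Gamma_+,E)$ for the \emph{proper Tate construction}.

\begin{lemma}\label{lemma:proper-tate}
If $\Gamma\neq1$ and $Y$ is a Segal $\Gamma$-space, then $\bS[Y^\Gamma]\to\bS[Y]^{\tau\Gamma}$ is a $p$-completion.
\end{lemma}
\begin{proof}
A spectrum with $\Gamma$-action on which $p$ is invertible is a retract of an induced one, so its proper Tate construction vanishes. We may therefore replace $\bS[Y]$ by its $p$-completion in the target, which by assumption turns the target into $\Phi^\Gamma((\Sigma^\infty_+Y)^\wedge_p)$. The claim follows as geometric fixed points commute with $p$-completion on bounded below spectra.
\end{proof}

\section{The Segal conjecture for loop spaces}\label{sec:loops}
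Throughout this section and the next one, $G$ is a finite $p$-group. If $X$ is a $G$-space, then $G\times S^1$ acts on $LX$.

\begin{prop}\label{prop:loops}
Let $X$ be an admissible $G$-complex.
\begin{enumerate}
\item For every $k$, the $(G\times C_{p^k})$-space $LX$ is Segal.
\item If $H\subset G$ and $x,x'\in X^H$, then the $H$-space $\Pi(x,x')$ of paths from $x$ to $x'$ in $X$ is Segal.
\end{enumerate}
\end{prop}
\begin{proof}
We treat both cases at once. Write $\Gamma$ for the group and $Z$ for the space in question, and let $J$ be the circle or the unit interval, respectively. We choose open subsets $J_1,J_2,\ldots$ of the interior of $J$ with pairwise disjoint closures. In the first case each $J_i$ is to be a free $C_{p^k}$-orbit of small open arcs, and in the second case a single open interval whose closure avoids the endpoints.

For a finite set $I$ of positive integers let $Z_I$ be the space of maps from $J\smallsetminus\bigcup_{i\in I}J_i$ to $X$, with the prescribed values at the endpoints in the second case. Then $Z_\varnothing=Z$. If $I\neq\varnothing$, then $Z_I$ is equivariantly equivalent to a finite power of $X$, with $C_{p^k}$ permuting the factors in the first case, and hence to a finite $\Gamma$-complex. It follows that
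\begin{equation*}
E_n=\lim_{\varnothing\neq I\subset\{1,\dots,n\}}\Sigma^\infty_+Z_I
\end{equation*}
is Segal, and hence so is $\lim_nE_n$. We claim that all geometric fixed points of the fibre of $\Sigma^\infty_+Z\to E_n$ are $n$-connective. The same then holds for the categorical fixed points, so that $\Sigma^\infty_+Z\simeq\lim_nE_n$, which will complete the proof.

Let $\Delta\subset\Gamma$, and let $\Delta_0\subset G$ be the kernel of its action on $J$. If $X^{\Delta_0}$ is empty, then so are all the $Z_I^\Delta$, and there is nothing to prove. Otherwise, write $B=Z^\Delta_{\{1,\dots,n\}}$. The cube $I\mapsto Z_I^\Delta$ consists of the iterated fibre products over $B$ of $n$ fibrations, the $i$-th of which records the extensions of a map over $J_i$. Each of its fibres $Q_i$ is a finite product of path spaces of $X^{\Delta_0}$, so it is non-empty and connected. The total cofibre of the cube $I\mapsto\bS[Z_I^\Delta]$ is the colimit over $B$ of the smash products
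\begin{equation*}
\bigwedge_{i=1}^n\mathrm{cofib}(\bS[Q_i]\to\bS),
\end{equation*}
whose factors are $2$-connective. Thus, the total cofibre is $2n$-connective, and the total fibre is $n$-connective as claimed.
\end{proof}

\begin{prop}\label{prop:orbit-loops}
If $X$ is an admissible $G$-complex, then the $C_{p^k}$-space $LO_G(X)$ is Segal for every $k$.
\end{prop}
\begin{proof}
Fix $H\subset G$ and write $Y=X^H$, $W=W_GH$. The space $L(Y_{hW})$ is the disjoint union of finitely many subspaces $L_w$, where $L_w$ consists of the loops whose monodromy is conjugate to $w\in W$. It suffices to treat one of these.

Let $w$ have order $p^i$ and centralizer $Z\subset W$. By Proposition~\ref{prop:loops} and Lemma~\ref{lemma:retracts}, $LY=(LX)^H$ is Segal for $Z\times C_{p^{k+i}}$. Let $N$ be the central subgroup generated by $(w,\zeta)$, where $\zeta$ is the standard generator of $C_{p^i}$. After rescaling, $(LY)^N$ is the space
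\begin{equation*}
Y_w=\{\alpha\colon\mathbb R\to Y : \alpha(t+1)=w\alpha(t)\},
\end{equation*}
and $\Gamma=(Z\times C_{p^{k+i}})/N$ is an extension of $C_{p^k}$ by $Z$. Applying both parts of Lemma~\ref{lemma:retracts}, we see that the $C_{p^k}$-space $E\cF\times_ZY_w$ is Segal, where $\cF$ is the family of subgroups of $\Gamma$ meeting $Z$ trivially.

By covering theory, its underlying space $(Y_w)_{hZ}$ is equivalent to $L_w$, compatibly with the rotation actions. As $C_{p^k}$ acts freely on the circle, the fixed points of $L_w$ agree with its homotopy fixed points, so this refines to a map of genuine $C_{p^k}$-spaces $E\cF\times_ZY_w\to L_w$. Let $C\subset C_{p^k}$ have order $m$. The lifts $C\to\Gamma$ correspond to the elements $v\in W$ with $v^m=w$, and the fixed points of such a lift on $Y_w$ are homeomorphic to $Y_v$. The $C$-fixed points of the source are therefore the disjoint union of the spaces $L_v$ over the $Z$-conjugacy classes of such $v$, and the above map traverses a loop $m$ times. This is an equivalence onto $L_w^C$, so $L_w$ is Segal.
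\end{proof}

\section{The comparison for topological cyclic homology}\label{sec:TC}
\subsection{Traces of permutations}
Let $B$ be a space with $G$-action. A point of $L\Sym(B)$ is a finite covering $T\to S^1$ together with a map $T\to B$. Construction~\ref{constr:trace} yields a $(G\times S^1)$-equivariant monoid map
\begin{equation}\label{eq:trace-sym}
L\Sym(B)\longrightarrow L(\Perf(B)^\simeq)\xrightarrow{\ \tr\ }\Omega^\infty\bS[LB].
\end{equation}
The next two lemmas are coherent forms of the fact that the trace of a permutation matrix counts its fixed points.

\begin{lemma}\label{lemma:additivity}
The trivial coverings form a submonoid $\Sym(LB)$ of $L\Sym(B)$, and on it \eqref{eq:trace-sym} agrees $(G\times S^1)$-equivariantly with the canonical map to $\Omega^\infty\bS[LB]$.
\end{lemma}
\begin{proof}
Both are equivariant monoid maps out of a free commutative monoid, and they agree on $LB$ by construction.
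\end{proof}

\begin{lemma}\label{lemma:vanishing}
On the subspace of those coverings that do not admit a section, \eqref{eq:trace-sym} is $(G\times S^1)$-equivariantly nullhomotopic.
\end{lemma}
\begin{proof}
Let $Y=(B^n)_{h\Sigma_n}$, let $\pi\colon E\to Y$ be the tautological $n$-sheeted covering, and let $r\colon E\to B$ be the evaluation map. The exact functor $\Perf(Y)\to\Perf(B)$ corresponding to $Y\subset\Sym(B)\to\Perf(B)^\simeq$ is $r_!\pi^*$. Thus, the restriction of \eqref{eq:trace-sym} to $LY$ is adjoint to a map that factors through
\begin{equation*}
t=\THH(\pi^*)\colon\bS[LY]\to\bS[LE].
\end{equation*}
The coverings without a section form the union $U$ of those components of $LY$ that are not hit by $L\pi$, and we have to show that $t$ vanishes on $\bS[U]$.

Writing $\delta$ for the diagonal of $Y$, base change provides a $G$-equivariant equivalence $(\pi\times\id)^*\delta_!\simeq(\id,\pi)_!\pi^*$ of functors $\Perf(Y)\to\Perf(E\times Y)$. As $\THH$ is symmetric monoidal, we get a $(G\times S^1)$-equivariant homotopy
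\begin{equation*}
(t\wedge\id)\circ\bS[L\delta]\simeq\bS[(\id,L\pi)]\circ t\colon\ \bS[LY]\to\bS[LE]\wedge\bS[LY].
\end{equation*}
Let $\chi\colon\bS[LY]\to\bS$ be the augmentation on $\bS[U]$ and zero on the complementary summand. After composing with $\id\wedge\chi$ and restricting to $\bS[U]$, the left hand side becomes $t|_{\bS[U]}$. The right hand side becomes zero because $L\pi$ misses $U$.
\end{proof}

\subsection{Two filtrations}
\begin{constr}\label{constr:P}
Let $X$ be a $G$-space. We write $P\subset L\Sym(O_G(X))$ for the subspace of connected coverings of $p$-power degree. Unravelling the definitions, a point of $P$ consists of a finite covering $T\to S^1$ with a fibrewise $G$-action and a $G$-map $T\to X$, such that $T/G$ is connected and of degree $p^j$ over $S^1$ for some $j$.

The components of $T$ are permuted transitively by $G$, and each of them covers $T/G$ with degree dividing $|G|$. They therefore have a common degree $p^\ell$ over $S^1$. This defines two locally constant functions $j,\ell$ on $P$, and if $|G|=p^e$, then
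\begin{equation}\label{eq:interleaving}
j\le\ell\le j+e.
\end{equation}
We use notation like $P^{\ell\le k}$ for the corresponding unions of components. Finally, restricting $\tau_k$ along $P\to L(\Perf(O_G(X))^\simeq)$ gives maps
\begin{equation*}
a_k\colon\bS[P]\to\TR^k(O_G(X))\qquad\text{with}\qquad Ra_{k+1}\simeq a_k.
\end{equation*}
\end{constr}

\begin{prop}\label{prop:key}
Assume that the $(G\times C_{p^k})$-space $LX$ is Segal. Then the composite
\begin{equation*}
\bS[P]\xrightarrow{\ a_k\ }\TR^k(O_G(X))\xrightarrow{\ \theta\ }\TR^k(X)^{hG}
\end{equation*}
is null on $\bS[P^{\ell>k}]$ after $p$-completion, and it restricts to a $p$-adic equivalence on $\bS[P^{\ell\le k}]$.
\end{prop}
\begin{proof}
Write $C=C_{p^k}$. By assumption, $\gamma_k\colon\TR^k(X)\to\bS[LX]^{hC}$ is a $p$-adic equivalence, so we may compose with $\gamma_k^{hG}$. By naturality of $\tau_k$ and \eqref{eq:tau}, the resulting map $\bS[P]\to\bS[LX]^{h(G\times C)}$ is adjoint to
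\begin{equation*}
P\longrightarrow(L\Sym X)^{hG}\xrightarrow{\ c_k^*\ }(L\Sym X)^{h(G\times C)}\longrightarrow\Omega^\infty\bS[LX]^{h(G\times C)}.
\end{equation*}
Here the first map sends a point of $P$ to the covering $T$ with its $G$-action and its map to $X$, the second one pulls $T$ back along $c_k$, and the last one is induced by \eqref{eq:trace-sym}.

If $\ell>k$, then every component of $c_k^*T$ has degree $p^{\ell-k}>1$. Thus, $c_k^*T$ has no section, and the first claim follows from Lemma~\ref{lemma:vanishing}.

If $\ell\le k$, then $c_k^*T$ is trivial. More precisely, $c_k^*T=S\times S^1$ for the transitive $(G\times C)$-set $S=\pi_0(c_k^*T)$, and $T=S\times_CS^1$. Every transitive $(G\times C)$-set arises this way, and a $G$-map $S\times_CS^1\to X$ is the same as a $(G\times C)$-map $S\to LX$. We conclude that
\begin{equation*}
P^{\ell\le k}\simeq O_{G\times C}(LX),
\end{equation*}
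and that on this subspace the composite of the first two maps is the map to $\Sym(LX)^{h(G\times C)}$ from Construction~\ref{constr:theta}. By Lemma~\ref{lemma:additivity}, the whole composite is therefore adjoint to $\sigma_{LX}$, which is a $p$-adic equivalence by assumption.
\end{proof}

We can now prove Theorem~\ref{intro:TC}:

\begin{thm}\label{thm:TC}
Let $X$ be an admissible $G$-complex. Then
\begin{equation*}
\theta\colon\TR(O_G(X))\to\TR(X)^{hG}\qquad\text{and}\qquad\theta\colon\TC(O_G(X))\to\TC(X)^{hG}
\end{equation*}
are $p$-adic equivalences.
\end{thm}
\begin{proof}
It suffices to treat $\TR$. Write $N=\pi_*(\bS[P]/p)$, and let $N^{j>k}$ and $N^{\ell>k}$ be the summands belonging to $P^{j>k}$ and $P^{\ell>k}$. By Propositions~\ref{prop:loops} and~\ref{prop:key}, $\theta a_k$ induces an isomorphism
\begin{equation*}
N/N^{\ell>k}\cong\pi_*\big(\TR^k(X)^{hG}/p\big).
\end{equation*}
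By Proposition~\ref{prop:orbit-loops}, we may also apply Proposition~\ref{prop:key} to the trivial group acting on $O_G(X)$. This has the same space $P$ and the same maps $a_k$, but now $\theta$ is the identity and $\ell$ is replaced by $j$. Thus, $a_k$ induces an isomorphism
\begin{equation*}
N/N^{j>k}\cong\pi_*\big(\TR^k(O_G(X))/p\big).
\end{equation*}
Under these isomorphisms, both $\theta$ and the maps $R$ become the canonical projections. By \eqref{eq:interleaving} we have
\begin{equation*}
N^{\ell>k+e}\subset N^{j>k}\subset N^{\ell>k},
\end{equation*}
so $\theta$ induces an isomorphism of pro-groups. It therefore induces isomorphisms on $\lim$ and $\lim^1$, and the theorem follows from the Milnor sequence.
\end{proof}

\begin{warn}
It is essential to pass to the limit. For $G=C_p$ and $X=*$, the group $\pi_0\THH(O_G(X))^\wedge_p$ has rank $p+1$, while $\pi_0(\THH(X)^{hG})^\wedge_p$ has rank $2$.
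\end{warn}

Combining the theorem with Theorem~\ref{thm:kinv}, we already get two $K$-theoretic statements without a restriction to high degrees.

\begin{cor}\label{cor:p-complete}
The $p$-completed connective $K$-theory of $\prod_{(H)}\bS_p[W_GH]$ is equivalent to the connective cover of $(K(\bS_p)^\wedge_p)^{BG}$.\qed
\end{cor}

\begin{cor}\label{cor:reduced}
Let $X$ be a finite $G$-complex such that all $X^H$ are simply connected. Then $\theta$ induces a $p$-adic equivalence
\begin{equation*}
\fib\big(A(O_G(X))\to A(O_G(*))\big)\longrightarrow\fib\big(A(X)\to A(*)\big)^{hG}.
\end{equation*}
\end{cor}
\begin{proof}
Both $O_G(X)\to O_G(*)$ and $X\to*$ induce equivalences on fundamental groupoids, so the two fibres can be computed in $\TC$.
\end{proof}

\section{The comparison for algebraic \texorpdfstring{$K$}{K}-theory}\label{sec:K}
To prove Theorem~\ref{intro:K} it remains to understand $\Kinv$. We first show that $\Perm_G(X)$ differs from $\Perf(O_G(X))$, as far as localizing invariants are concerned, by a $p$-completion at the non-trivial subgroups. This makes their contribution to $\Kinv$ disappear in positive degrees.

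\begin{prop}\label{prop:strata}
Let $G$ be a finite $p$-group and let $X$ be an admissible $G$-complex. Then $\Perm_G(X)$ has a finite filtration by thick subcategories, with one subquotient for each conjugacy class $(H)$ with $X^H\neq\varnothing$, starting with $H=1$. Write $R_H=\bS[\Omega(X^H_{hW_GH})]$. Up to idempotent completion, the subquotient is $\Perf(R_1)$ for $H=1$ and $\Perf((R_H)^\wedge_p)$ for $H\neq1$, and $\Theta$ induces the extension of scalars from $\Perf(R_H)\simeq\Perf(X^H_{hW_GH})$.
\end{prop}
\begin{proof}
For $x\in X^H$ let $o_{H,x}$ be the image of the corresponding orbit under $\Theta$. It is induced from the $H$-equivariant object $y(x)$, so that
\begin{equation}\label{eq:corep}
\hom(o_{H,x},E)\simeq(E_x)^{hH}
\end{equation}
for every $E\in\Perf(X)^{hG}$. For a family $\cF$ let $\cP_\cF$ be the thick subcategory generated by the $o_{H,x}$ with $H\in\cF$. It contains $E\wedge G/H_+$ for all $E\in\Perm_G(X)$ and $H\in\cF$. We obtain the filtration from a maximal chain of families.

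Let $\cF'\subset\cF$ differ by the conjugacy class of $H$. If $X^H$ is empty, then $\cP_\cF=\cP_{\cF'}$. Otherwise $X^H$ is connected, so the quotient is generated by $o=o_{H,x}$ for a single $x\in X^H$. Write $E\cF'$ as a filtered colimit of finite $G$-complexes, and consider for $E\in\cP_\cF$ the resulting cofibre sequence of ind-objects
\begin{equation*}
E\wedge E\cF'_+\to E\to E\wedge\widetilde E\cF'.
\end{equation*}
The first term is an ind-object of $\cP_{\cF'}$. The last one is right orthogonal to $\cP_{\cF'}$ by \eqref{eq:corep}, since $\widetilde E\cF'$ is equivariantly contractible for each group in $\cF'$. As the subgroups of $H$ that lie in $\cF'$ are precisely the proper ones, we conclude that
\begin{equation*}
\hom_{\cP_\cF/\cP_{\cF'}}(o,E)\simeq\hom(o,E\wedge\widetilde E\cF')\simeq(E_x)^{\tau H}.
\end{equation*}
For $E=o$ we have $E_x=\bS[Y]$ with $Y=\coprod_{gH\in G/H}\Pi(x,gx)$. This $H$-space is a finite disjoint union of spaces induced from path spaces, so it is Segal by Proposition~\ref{prop:loops}. Moreover, $Y^H\simeq\Omega(X^H_{hW_GH})$, and the map of endomorphism rings induced by $\Theta$ is the canonical map $\bS[Y^H]\to\bS[Y]^{\tau H}$. This is an equivalence for $H=1$, and a $p$-completion otherwise by Lemma~\ref{lemma:proper-tate}.
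\end{proof}

The trivial subgroup is taken care of by arithmetic. For a ring $R$, we consider the maps induced by the forgetful functor $\Perf(R[G])\to\Fun(BG,\Perf(R))$.

\begin{prop}\label{prop:arithmetic}
For every finite $p$-group $G$, the map $\Kinv(\Z[G])\to\Kinv(\Z)^{hG}$ is $1$-truncated.
\end{prop}
\begin{proof}
All spectra in this proof are implicitly $p$-completed. We write $\varphi(R)$ for the fibre of $K(R[G])\to K(R)^{hG}$, and $\psi(R)$ for the corresponding fibre for $\Kinv$. By Theorem~\ref{thm:kinv}, $\psi(\Z_p)$ is $0$-truncated. Moreover,
\begin{equation*}
\fib\big(\psi(\Z)\to\psi(\Z_p)\big)\simeq\fib\big(\varphi(\Z)\to\varphi(\Z_p)\big)\simeq\fib\big(\varphi(\Z[1/p])\to\varphi(\Q_p)\big).
\end{equation*}
Here the first equivalence holds as $\TC$ does not distinguish these rings from their $p$-completions. The second one follows from the localization sequences, as the categories of $p$-power torsion perfect modules do not change under $p$-completion. It is therefore enough to show that $\varphi(R)$ is $1$-truncated for $R=\Z[1/p]$ and $R=\Q_p$.

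For such $R$ we have $\Perf(R[G])=\Fun(BG,\Perf(R))$. The case $n=0$ of \cite[Theorem~B]{cmnn} says that $L_{K(1)}K$ commutes with homotopy fixed points for finite $p$-groups acting on $R$-linear categories, so
\begin{equation*}
L_{K(1)}K(R[G])\simeq(L_{K(1)}K(R))^{hG}.
\end{equation*}
We are thus reduced to showing that $K(R[G])\to L_{K(1)}K(R[G])$ is $1$-truncated for every finite $p$-group $G$, including the trivial one.

The ring $R[G]$ is a finite product of Azumaya algebras over rings of $p$-integers in number fields or over $p$-adic fields, respectively. The Schur indices of a $p$-group are at most $2$ \cite{roquette}, so each factor is Morita equivalent to an Azumaya algebra of degree at most $2$. The $K$-theory of the latter is a retract of the $K$-theory of its Severi--Brauer scheme $V$ \cite[\S8]{quillen}. This is a finite-dimensional Noetherian $\Z[1/p]$-scheme whose residue fields have virtual mod $p$ cohomological dimension at most $3$. For such a scheme, $K(V)\to L_{K(1)}K(V)$ is $1$-truncated by the Quillen--Lichtenbaum conjecture, see \cite{ro} or \cite[Theorem~1.2]{cm}.
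\end{proof}

\begin{thm}\label{thm:K}
Let $G$ be a finite $p$-group and let $X$ be an admissible $G$-complex. Then $\TC(\Perm_G(X))\to\TC(X)^{hG}$ is a $p$-adic equivalence, and
\begin{equation*}
K(\Perm_G(X))^\wedge_p\longrightarrow(A(X)^\wedge_p)^{hG}
\end{equation*}
is $1$-truncated.
\end{thm}
\begin{proof}
As $\TC$ is localizing and $\TC(R_H)\to\TC((R_H)^\wedge_p)$ is a $p$-adic equivalence, Proposition~\ref{prop:strata} shows that $\TC(O_G(X))\to\TC(\Perm_G(X))$ is a $p$-adic equivalence. The first statement thus follows from Theorem~\ref{thm:TC}.

For the second statement it now suffices to show that the map $g$ in
\begin{equation*}
\Kinv(X_{hG})\xrightarrow{\ f\ }\Kinv(\Perm_G(X))\xrightarrow{\ g\ }\Kinv(X)^{hG}
\end{equation*}
is $1$-truncated, where $f$ is induced by the first step of the filtration. The composite $gf$ is natural in $X$. As $X$ is simply connected, Theorem~\ref{thm:kinv} identifies it with the map from Proposition~\ref{prop:arithmetic}, so it is $1$-truncated. On the other hand, the cofibre of $f$ has a finite filtration with subquotients
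\begin{equation*}
\Kinv((R_H)^\wedge_p)\simeq\Kinv(\Z_p[W_GH]),
\end{equation*}
so it is $0$-truncated by Theorem~\ref{thm:kinv}. We conclude using the fibre sequence $\fib(gf)\to\fib(g)\to\mathrm{cofib}(f)$.
\end{proof}

\subsection{Descent and completion}
Recall that the smooth Whitehead spectrum $\Wh(B)$ is, up to negative homotopy groups, the cofibre of the map $\bS[B]\to A(B)$ induced by $y$. For a compact smooth manifold $B$, the space $\Omega^{\infty+1}\Wh(B)$ is its stable $h$-cobordism space \cite{wjr}.

\begin{cor}\label{cor:galois}
Let $M$ be a connected finite complex whose fundamental group $G$ is a finite $p$-group. Then the transfers
\begin{equation*}
A(M)\to A(\widetilde M)^{hG}\qquad\text{and}\qquad\Wh(M)\to\Wh(\widetilde M)^{hG}
\end{equation*}
are $1$-truncated after $p$-completion, and $\TC(M)\to\TC(\widetilde M)^{hG}$ is a $p$-adic equivalence.
\end{cor}
\begin{proof}
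The free $G$-complex $\widetilde M$ is admissible, we have $O_G(\widetilde M)\simeq M$, and $\Theta$ is the pullback functor. By Proposition~\ref{prop:strata} it identifies $\Perf(M)$ with $\Perm_G(\widetilde M)$, which proves the claims for $A$ and $\TC$. By construction, $\theta$ is compatible with $\sigma_{\widetilde M}\colon\bS[M]\to\bS[\widetilde M]^{hG}$. The latter is a $p$-adic equivalence by Carlsson's theorem, and the claim for $\Wh$ follows.
\end{proof}

Let now $G$ be any finite group. The spectra $K(\Perf(X)^{hH})$ for $H\subset G$ are the fixed points of a genuine $G$-spectrum \cite[Section~2]{cmnn}. The subcategories $\Perm_H(X)$ are closed under restriction and induction, so the same holds for the spectra $K(\Perm_H(X))$. In particular, we can complete at the augmentation ideal $I$ of the Burnside ring.

\begin{cor}\label{cor:completion}
Let $G$ be a finite group and let $X$ be an admissible $G$-complex. Then for every prime $p$ the map
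\begin{equation*}
K(\Perm_G(X))^\wedge_{(p,I)}\longrightarrow(A(X)^\wedge_p)^{hG}
\end{equation*}
is $1$-truncated.
\end{cor}
\begin{proof}
The $I$-completion of a $G$-spectrum $E$ is $F(\kappa,E)$, where $\kappa$ is the smash product of the fibres of $\bS\to\bS[a^{-1}]$ over a finite set of generators $a$ of $I$. The marks of $I$ at a subgroup $H$ are all divisible by $p$ if and only if $H$ is a $p$-group. Comparing geometric fixed points, we get $\kappa/p\simeq\Sigma^\infty_+E\cF/p$ for the family $\cF$ of $p$-subgroups. Thus, $(E^G)^\wedge_{(p,I)}$ is the limit of the spectra $(E^H)^\wedge_p$ over the orbits $G/H$ with $H\in\cF$. The homotopy $G$-fixed points are the corresponding limit of the homotopy $H$-fixed points, so the map in question is a limit of maps covered by Theorem~\ref{thm:K}.
\end{proof}

\section{Homotopy actions of cyclic groups on finite spectra}\label{sec:swan}
In this section $G$ is a cyclic $p$-group, and we write $\cD(G)=\Fun(BG,\Perf(\bS_p))$. The mapping spectra in the Verdier quotient
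\begin{equation*}
\St(G)=\cD(G)/\Perf(\bS_p[G])
\end{equation*}
are the Tate constructions $\hom(X,Y)^{tG}$, see \cite[Section~I.3]{ns} or \cite{krause}.

\begin{constr}
Let $\lambda$ be a faithful complex character of $G$. The reduced complex $K$-theory of $BG$ is a $\Z_p$-module, so for every $k\in\Z_p$ the virtual bundle $k(\lambda-1)$ defines a stable spherical fibration over $BG$. This is an invertible object $\xi^k$ of $\Fun(BG,\Sp^\omega)$, and we use the same notation for its image in $\cD(G)$.
\end{constr}

The sphere $S^\lambda$ is obtained from $S^0$ by attaching free cells, so that $\xi^1\simeq\Sigma^{-2}\xi^0$ in $\St(G)$. Below we identify $\Z_p/\Z$ with a set of representatives containing $0$.

\subsection{Tate cohomology and the Steenrod algebra}
Let $\cA$ be the mod $p$ Steenrod algebra and let $\cA(n)$ be the subalgebra generated by $\beta,P^1,\dots,P^{p^{n-1}}$; for $p=2$ we read $\beta=\mathrm{Sq}^1$ and $P^i=\mathrm{Sq}^{2i}$. Let $x\in H^1(BC_p;\F_p)$ be a generator, and set $u=\beta x$ and $\Lambda=H^*(BC_p;\F_p)[u^{-1}]$. By a \emph{$\Lambda$-$\cA$-module} we mean a finitely generated graded $\Lambda$-module with an $\cA$-action satisfying the Cartan formula.

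For $k\in\Z_p$ we let $\Lambda_k$ be the free $\Lambda$-module on a generator $e_k$ of degree $0$, with
\begin{equation*}
\beta e_k=0,\qquad P^ie_k=\binom ki u^{(p-1)i}e_k.
\end{equation*}
As $\beta(xu^j)=u^{j+1}$, it has no non-trivial graded $\Lambda$-submodules stable under $\beta$.

\begin{lemma}\label{lemma:filtration}
Every $\Lambda$-$\cA$-module has a finite filtration whose subquotients are suspensions of modules $\Lambda_k$.
\end{lemma}
\begin{proof}
It suffices to find such a submodule in any $M\neq0$. As $\cA(n)$ is finite and connected, there is a non-zero homogeneous element $m_n\in M$ killed by its augmentation ideal. Choose $k_n\in\Z$ such that $u^{k_n}m_n$ has degree $0$ or $1$. There are only finitely many elements in these degrees, and $\Z_p$ is compact. After passing to a subsequence, we may therefore assume that $m=u^{k_n}m_n$ is independent of $n$ and that $k_n$ converges to some $k\in\Z_p$. The Cartan formula gives $\beta m=0$ and $P^im=\binom{k_n}iu^{(p-1)i}m$ for $i<p^n$. Thus, $e_k\mapsto m$ defines a non-zero map $\Sigma^{|m|}\Lambda_k\to M$, which is necessarily injective.
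\end{proof}

The theorem of Lin and Gunawardena \cite{ldma,agm} states that
\begin{equation}\label{eq:lin}
\Ext_\cA^{*,*}(\Sigma\Lambda,\F_p)\cong\Ext_\cA^{*,*}(\F_p,\F_p).
\end{equation}
For $k\in\Z$, the module $\Lambda_k$ is a suspension of $\Lambda$. The remaining ones are invisible:

\begin{lemma}\label{lemma:ext}
If $k\notin\Z$, then $\Ext_\cA^{*,*}(\Lambda_k,\F_p)=0$.
\end{lemma}
\begin{proof}
Let $\Lambda'\subset\Lambda$ be the invariants of $\mathrm{Aut}(C_p)$ and set $\Lambda'_k=\Lambda'e_k$. As an $\cA$-module, $\Lambda_k$ is the sum of the $\Sigma^{2i}\Lambda'_{k+i}$ for $0\le i\le p-2$. By duality it is therefore enough to show that $\Tor^\cA(\F_p,\Sigma\Lambda'_k)=0$ for all $k\notin\Z$.

Write $q=2(p-1)$. We recall from \cite[\S2]{agm} that there is a directed system of $\cA(n)$-$\cA(n-1)$-bimodules $B(n)$ with compatible isomorphisms $B(n)\otimes_{\cA(n-1)}\F_p\cong\Sigma\Lambda'$. Each $B(n)$ is free as a right module, and it is free as a left module on one generator in every degree divisible by $qp^n$. For degree reasons, the right action on $\F_p\otimes_{\cA(n)}B(n)$ is trivial. Hence
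\begin{equation}\label{eq:tor}
\Tor_s^{\cA(n)}(\F_p,\Sigma\Lambda')\cong\bigoplus_{r\equiv0\bmod p^n}\Sigma^{qr}\Tor_s^{\cA(n-1)}(\F_p,\F_p),
\end{equation}
and for $N>n$ the map to $\Tor^{\cA(N)}$ kills all summands with $r\not\equiv0\bmod p^N$.

Every class over $\cA$ comes from some $z\in\Tor_{s,t}^{\cA(n)}(\F_p,\Sigma\Lambda'_k)$. Let $D$ be the finite set of degrees in which $\Tor_s^{\cA(n-1)}(\F_p,\F_p)$ is non-zero. For $N>n$ we choose an integer $k_N\equiv k\bmod p^N$ that is divisible by $p-1$. Then $e_k\mapsto u^{k_N}$ defines an isomorphism $\Lambda'_k\cong\Sigma^{-2k_N}\Lambda'$ of $\cA(N)$-modules. If the image of $z$ over $\cA(N)$ is non-zero, then \eqref{eq:tor} shows that $t+2k_N=qr+d$ for some $d\in D$ and some $r\equiv0\bmod p^N$. Thus, $d-t$ is even and $k\equiv(d-t)/2\bmod p^N$. As $D$ is finite and $k\notin\Z$, this is impossible for large $N$.
\end{proof}

\subsection{The stable module category}
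\begin{prop}\label{prop:Cp}
Smashing with the objects $\xi^k$ defines an equivalence
\begin{equation*}
\bigoplus_{k\in\Z_p/\Z}\Perf(\bS_p)\simeq\St(C_p).
\end{equation*}
\end{prop}
\begin{proof}
For $X\in\cD(C_p)$, the Tate cohomology $M(X)=H^*(X_{hC_p};\F_p)[u^{-1}]$ is a $\Lambda$-$\cA$-module, and the Thom isomorphism shows that $M(X\wedge\xi^k)\cong M(X)\otimes_\Lambda\Lambda_k$. There is a strongly convergent spectral sequence
\begin{equation}\label{eq:adams}
\Ext_\cA^{s,t}(\Sigma M(X),\F_p)\Longrightarrow\pi_{t-s}X^{tC_p},
\end{equation}
obtained as an inverse limit of Adams spectral sequences, whose edge homomorphism records the effect of a class on continuous cohomology \cite{cmp,lr}. By \eqref{eq:lin} and Lemma~\ref{lemma:ext}, $(\xi^k)^{tC_p}$ is $\bS_p$ for $k=0$ and zero for $k\notin\Z$. The functor is therefore fully faithful.

We show by induction on the length of $M(X)$ that $X$ lies in its essential image. If $M(X)=0$, then $\F_p\wedge X$ is perfect over $\F_p[C_p]$. Hence also $M(\hom(X,X))=0$, and $X$ vanishes in $\St(C_p)$ by \eqref{eq:adams}.

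Otherwise we choose a filtration of $M(X)$ as in Lemma~\ref{lemma:filtration}. The essential image is closed under smashing with each $\xi^k$, so we may assume that some subquotient has the form $\Sigma^d\Lambda$, and we take $d$ minimal with this property. By \eqref{eq:lin} and Lemma~\ref{lemma:ext}, the subquotients only contribute to \eqref{eq:adams} in the range $t-s\ge d$. In particular, for $t=d$ they only contribute with $s=0$, so that no cancellation is possible there. Thus, the $E_2$-term vanishes for $t-s<d$ and is non-zero for $(s,t)=(0,d)$.

We obtain a class in $\pi_dX^{tC_p}$ with non-zero image under the edge homomorphism. It is represented by a map $f\colon\bS_p\wedge S^{d-N\lambda}\to X$ in $\cD(C_p)$ for some $N\ge0$, and $M(f)\colon M(X)\to\Sigma^d\Lambda$ is non-zero, hence surjective. The cofibre of $f$ therefore lies in the essential image by induction. So does the source of $f$, and hence so does $X$.
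\end{proof}

\begin{prop}\label{prop:cyclic}
Let $G\neq1$ and $\overline G=G/C_p$. Then
\begin{equation*}
\iota\colon\bigoplus_{k\in\Z_p/\Z}\cD(\overline G)\longrightarrow\cD(G)\longrightarrow\St(G),\qquad(Y_k)_k\longmapsto\bigoplus_k\xi^k\wedge\inf\nolimits_{\overline G}^GY_k
\end{equation*}
is an equivalence.
\end{prop}
\begin{proof}
For bounded below $E$ we have $E^{tG}\simeq(E^{tC_p})^{h\overline G}$ by \cite[Lemma~II.4.1]{ns}. For $Y\in\cD(\overline G)$ and $X\in\cD(G)$ it follows that
\begin{equation*}
\hom_{\St(G)}(\xi^k\wedge\inf Y,X)\simeq\hom(Y,X_k)^{h\overline G},\qquad\text{where }X_k=(\xi^{-k}\wedge X)^{tC_p}.
\end{equation*}
By Proposition~\ref{prop:Cp}, each $X_k$ is a perfect $\bS_p$-module, and almost all of them vanish. Thus, $X\mapsto(X_k)_k$ is right adjoint to $\iota$. The unit is an equivalence by the computation of $(\xi^k)^{tC_p}$. Finally, if all $X_k$ vanish, then $X$ vanishes in $\St(C_p)$. This means that $\hom(X,X)^{tC_p}=0$, whence $\hom(X,X)^{tG}=0$. The right adjoint is therefore conservative, and $\iota$ is an equivalence.
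\end{proof}

\begin{thm}\label{thm:swan}
The category $\cD(C_{p^n})$ is generated as a thick subcategory by smash products of orbits with spheres of $p$-adic virtual representations, and
\begin{equation*}
K(\cD(C_{p^n}))\simeq\bigoplus_{i=0}^n\ \bigoplus_{(\Z_p/\Z)^i}K(\bS_p[C_{p^{n-i}}]).
\end{equation*}
The summands indexed by $0\in(\Z_p/\Z)^i$ for $0\le i\le n$ form the $K$-theory of the thick subcategory generated by the orbits.
\end{thm}
\begin{proof}
By Proposition~\ref{prop:cyclic}, the quotient of $\cD(G)$ by $\Perf(\bS_p[G])$ is $\bigoplus_{\Z_p/\Z}\cD(\overline G)$, and the quotient functor has an exact section. The localization sequence therefore splits, and the first two statements follow by induction on $n$. The non-free orbits of $G$ are precisely the images of the orbits of $\overline G$ under the restriction of this section to the summand $k=0$, so the last statement follows by the same induction.
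\end{proof}

We close by returning to the literal form of the homotopy limit problem.

\begin{cor}\label{cor:kernel}
Let $G=C_{p^n}$ and $d\ge3$. Then
\begin{equation*}
\pi_dK(\Fun(BG,\Sp^\omega))^\wedge_p\longrightarrow\pi_d(A(*)^\wedge_p)^{BG}
\end{equation*}
is split surjective, and its kernel is isomorphic to $\pi_d$ of the $p$-completion of
\begin{equation}\label{eq:kernel}
\bigoplus_{i=1}^n\ \bigoplus_{(\Z_p/\Z)^i\smallsetminus\{0\}}K(\bS_p[C_{p^{n-i}}]).
\end{equation}
\end{cor}
\begin{proof}
By Theorem~\ref{thm:K}, the restriction of this map to $K(\Perm_G(*))^\wedge_p$ is bijective on $\pi_d$ and injective on $\pi_{d-1}$. It is therefore split surjective, and its kernel is $\pi_d$ of the $p$-completed cofibre of $K(\Perm_G(*))\to K(\Fun(BG,\Sp^\omega))$.

This cofibre does not change if we divide both categories by $\Perf(\bS[G])$. The functor
\begin{equation*}
\Fun(BG,\Sp^\omega)/\Perf(\bS[G])\to\St(G)
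\end{equation*}
is fully faithful, as Tate constructions of finite spectra only depend on their $p$-completions. Its image contains the generators from Theorem~\ref{thm:swan}, so it is an equivalence up to idempotent completion, and it preserves the orbits. We may therefore compute the cofibre over $\bS_p$, where it is \eqref{eq:kernel} by Theorem~\ref{thm:swan}.
\end{proof}

\end{document}
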